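\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\alg}{\textsf{ALG}}
\newcommand{\opt}{\textsf{OPT}}
\newcommand{\E}{\mathop{{}\mathrm{E}}\nolimits}
\newcommand{\one}{\mathbf{1}}

\title{Online Stochastic Matching via Ordered Pairs and Sampled Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online stochastic matching, the online vertices of a bipartite graph are drawn independently from known distributions and must be matched as they arrive. Tang, Wu, and Wu (STOC 2022) studied the vertex-weighted problem with both i.i.d.\ and non i.i.d.\ arrivals. We improve the best known results in both models.

For non i.i.d.\ arrivals, we give a $0.7$-competitive integral algorithm, improving the $0.69$ ratio of Chen, Huang, and Sun (FOCS 2024). We also show that the hardness bound $3/4$ of Tang, Wu, and Wu is not tight. No integral algorithm beats $0.747$, and no fractional algorithm beats $0.7477$.

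For i.i.d.\ arrivals, we achieve the optimal ratio $1-e^{1-e}\approx 0.8206$, up to an arbitrarily small loss, in polynomial time and for arbitrary edge weights with free disposal. The best previous ratio for this problem was $0.706$. D\"utting, Feldman, and Molina (2026) recently reached $1-e^{1-e}$ without edge weights, by an algorithm that does not run in polynomial time.
\end{abstract}

\section{Introduction}

Karp, Vazirani, and Vazirani~\cite{KVV} showed that $1-1/e$ is the optimal competitive ratio for online bipartite matching against an adversary. Feldman et al.~\cite{FMMM} showed that one can do better when the online vertices are i.i.d.\ samples from a known distribution, and a long line of work improved their ratio~\cite{MOS,JL,HS}. Tang, Wu, and Wu~\cite{TWW} allowed each online vertex to have its own distribution. For vertex-weighted graphs in this non i.i.d.\ model, they obtained a $0.718$-competitive fractional algorithm, a $0.666$-competitive integral algorithm, and a hardness bound of $0.75$. For i.i.d.\ arrivals, their fractional and integral ratios are $0.731$ and $0.704$.

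Both models have seen progress since. Chen, Huang, and Sun~\cite{CHS} raised the integral non i.i.d.\ ratio to $0.69$. For i.i.d.\ arrivals, Huang, Shu, and Yan~\cite{HSY} achieved $0.716$ with vertex weights, and $0.706$ in the more general setting of edge weights with free disposal. Chierichetti et al.~\cite{CGPV} proved that no integral algorithm beats
\[
\Gamma := 1-e^{1-e}=0.8206\ldots,
\]
even on unweighted graphs. D\"utting, Feldman, and Molina~\cite{DFM} matched this bound on unweighted graphs. Their guarantee holds for each offline vertex separately, so it also covers vertex weights. Their algorithm does not run in polynomial time, and their analysis does not control which edge an offline vertex receives.

\subsection{Our Results}

\paragraph{Non I.I.D.\ Arrivals.}
We give an integral algorithm that matches every offline vertex with at least $0.7$ times the probability that the optimal matching does (Theorem~\ref{thm:noniid}). It is therefore $0.7$-competitive for all vertex weights. It needs neither the arrival order nor any assumption on the type probabilities.

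The natural target in this model is the bound $3/4$ of~\cite{TWW}. We prove that it cannot be reached, even fractionally, using instances with at most twelve offline vertices (Theorem~\ref{thm:hard}). We do not determine the optimal ratio. For integral algorithms it lies in $[0.7,0.747]$. For fractional algorithms we improve only the hardness, and the $0.718$ of~\cite{TWW} remains the best guarantee.

\paragraph{I.I.D.\ Arrivals.}
We give a polynomial-time algorithm with ratio $\Gamma-\varepsilon-n^{-1/2}$ for $n$ i.i.d.\ arrivals and arbitrary edge weights with free disposal (Theorem~\ref{thm:iid}). By~\cite{CGPV}, the constant is optimal among integral algorithms. Thus the unweighted, vertex-weighted, and free disposal problems have the same asymptotic competitive ratio, and it can be approached efficiently.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|c|c|c|}
\hline
Arrival & Setting & \cite{TWW} & Previous best & This paper\\ \hline
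Non i.i.d. & Vertex-weighted, integral & $0.666$ & $0.69$~\cite{CHS} & $\mathbf{0.7}$\\
 & Hardness, integral & $0.75$ & $0.75$~\cite{TWW} & $\mathbf{0.747}$\\
 & Hardness, fractional & $0.75$ & $0.75$~\cite{TWW} & $\mathbf{0.7477}$\\ \hline
I.I.D. & Vertex-weighted, any running time & $0.704$ & $\Gamma$~\cite{DFM} & $\Gamma$\\
 & Vertex-weighted, polynomial time & $0.704$ & $0.716$~\cite{HSY} & $\boldsymbol{\Gamma}$\\
 & Edge-weighted with free disposal & -- & $0.706$~\cite{HSY} & $\boldsymbol{\Gamma}$\\ \hline
\end{tabular}
\caption{Previous and new bounds. The i.i.d.\ rows concern integral algorithms and omit lower-order terms.}
\end{table}

\subsection{Our Techniques}

\paragraph{Ordered Pairs.}
Our non i.i.d.\ algorithm builds on that of~\cite{CHS}, which turns each arrival into a choice between two offline vertices. From that work we take this reduction, the rule for choosing between two vertices of equal standing, and the product bound of Lemma~\ref{lem:sets}. The difficult case is an arrival that the offline statistics mostly assign to one vertex $u$. There, \cite{CHS} sometimes offers it to $u$ alone.

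We offer it to $u$ first and to a second vertex if $u$ is taken. Second choices are an old device~\cite{FMMM,MOS,JL}; the new point is a guarantee for the second vertex that holds under arbitrary correlation with $u$. The guarantee improves with the number of chances $u$ has already had, and this lets us give $u$ priority more often.

\paragraph{Sampled Capacities.}
Our i.i.d.\ algorithm uses the framework of~\cite{DFM}. They replace the random arrivals by their means, give the offline vertices hidden exponential capacities, and follow the posterior mean of the optimal fractional solution. We add two ideas.

First, we keep following that solution after a vertex is matched. A vertex that holds an edge of weight at least $w$ has already revealed a small capacity, so little is wasted on it. This yields the same integral inequality at every weight level. Second, a constant number of stratified samples can replace the posterior mean. We also give a short new proof of the direction of their offline identity that we need.

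\subsection{Paper Organization}
Section~\ref{sec:prelim} defines the models. Section~\ref{sec:iid} treats i.i.d.\ arrivals. Section~\ref{sec:noniid}, which can be read independently of it, contains the algorithm and the hardness result for non i.i.d.\ arrivals.

\subsection{Related Work}
Free disposal was introduced by Feldman et al.~\cite{FKMMP}, and the accounting by weight levels is due to Devanur et al.~\cite{DHKMY}. Without free disposal, no algorithm beats $0.703$ for edge-weighted i.i.d.\ arrivals~\cite{HSY}. Following conditional expectations of an offline optimum is the approach of~\cite{TWW}; Kesselheim et al.~\cite{KMPS} develop it into a general method. The constraint behind Lemma~\ref{lem:budget} appears in~\cite{GKS,TWW,CHS}, and the lemma itself is a non i.i.d.\ form of the converse Jensen inequality of Huang and Shu~\cite{HS}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Online Stochastic Matching.}
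There is a set $L$ of offline vertices and there are online vertices $v_1,\dots,v_n$, numbered in order of arrival. Vertex $v_j$ has a type $t_j$, which specifies its edges. The types are drawn independently from known distributions with finite supports. The order is fixed in advance but need not be known. When $v_j$ arrives, the algorithm learns its identity and type, and irrevocably matches it to an available neighbor or discards it. A fractional algorithm may split $v_j$ among its neighbors, each of which can absorb one unit in total.

We write $\opt$ for a maximum weight matching of the realized graph, chosen by a fixed rule, and also for its weight. An algorithm is $c$-competitive if $\E[\alg]\ge c\cdot\E[\opt]$ on every instance.

\paragraph{Weights.}
In the vertex-weighted problem, matching $u\in L$ earns $w_u\ge0$. In the edge-weighted problem with free disposal, the edge between $u$ and type $i$ has weight $w_{ui}\ge0$, which is zero for a non-edge. The algorithm may assign several online vertices to $u$, and earns the largest weight assigned to $u$. If all edges at $u$ have equal weight, only the first assignment matters. So the vertex-weighted problem is a special case.

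\paragraph{Poisson Arrivals.}
In the i.i.d.\ model, let $\lambda_i>0$ be $n$ times the probability of type $i$. In the corresponding Poisson model, the types arrive during $[0,1]$ by independent Poisson processes of rates $\lambda_i$. We write $\opt_{\mathrm P}$ for the expected optimum in the Poisson model, and $\opt_k$ for the expected optimum with exactly $k$ i.i.d.\ arrivals. Running times assume that the distribution is given explicitly and that we can sample and compute with real numbers.

\section{I.I.D.\ Arrivals}\label{sec:iid}

\begin{theorem}\label{thm:iid}
For every $\varepsilon>0$, there is a $(\Gamma-\varepsilon-n^{-1/2})$-competitive algorithm for i.i.d.\ edge-weighted online stochastic matching with free disposal. It solves $O(\varepsilon^{-4})$ transportation problems and otherwise runs in expected polynomial time. In the Poisson model, the ratio is $\Gamma-\varepsilon$.
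\end{theorem}

Section~\ref{sec:bench} bounds the benchmark, Section~\ref{sec:iidalg} gives the algorithm in the Poisson model, and Section~\ref{sec:iidproof} proves the theorem.

\subsection{Exponential Capacities}\label{sec:bench}

For supplies $a\ge0$ and capacities $c\ge0$, define
\[
M(a,c)=\max\Big\{\sum_{u,i}w_{ui}z_{ui}\ :\ \sum_u z_{ui}\le a_i\ \ \forall i,\quad \sum_i z_{ui}\le c_u\ \ \forall u,\quad z\ge0\Big\}.
\]
This function is continuous, concave, and positively homogeneous. The dual program minimizes $a\cdot q+c\cdot\pi$ over $q,\pi\ge0$ with $q_i+\pi_u\ge w_{ui}$. Let $Z=(Z_u)_{u\in L}$ be independent exponential variables of mean one. The next lemma is due to~\cite{DFM}, who prove that equality holds. Our proof is different.

\begin{lemma}\label{lem:dual}
$\opt_{\mathrm P}\le\E[M(\lambda,Z)]$.
\end{lemma}
\begin{proof}
We first show that for integral $a$ and $c$,
\begin{equation}\label{eq:euler}
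M(a,c)\le\sum_{i:\,a_i>0} a_i\big(M(a,c)-M(a-e_i,c)\big)+\sum_u c_u\big(M(a,c+e_u)-M(a,c)\big).
\end{equation}
If $(q,\pi)$ and $(q',\pi')$ are optimal dual solutions, then $(q\vee q',\pi\wedge\pi')$ and $(q\wedge q',\pi\vee\pi')$ are feasible and have the same total value, so both are optimal. Hence one optimal solution $(q,\pi)$ minimizes every $\pi_u$ simultaneously. By linear programming sensitivity, this $\pi_u$ is the right derivative of $M$ in $c_u$. By integrality of network flows, $M(a,\cdot)$ is affine between $c$ and $c+e_u$. So $M(a,c+e_u)-M(a,c)=\pi_u$. Weak duality gives $M(a,c)-M(a-e_i,c)\ge q_i$. Since $M(a,c)=a\cdot q+c\cdot\pi$, we obtain \eqref{eq:euler}.

For $\tau\ge0$, let $a_i$ be Poisson with mean $e^\tau\lambda_i$, and let $c_u$ be geometric on $\{1,2,\dots\}$ with mean $e^\tau$, all independent. Put $\Phi(\tau)=\E[M(a,c)]$, so that $\Phi(0)=\opt_{\mathrm P}$. For any function $\phi$ of linear growth, differentiating the two mass functions gives
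\[
\frac{d}{d\tau}\E[\phi(a_i)]=\E\big[a_i(\phi(a_i)-\phi(a_i-1))\big],\qquad
\frac{d}{d\tau}\E[\phi(c_u)]=\E\big[c_u(\phi(c_u+1)-\phi(c_u))\big].
\]
So \eqref{eq:euler} implies $\Phi'\ge\Phi$. By homogeneity and Jensen's inequality,
\[
\opt_{\mathrm P}\le e^{-\tau}\Phi(\tau)=\E[M(e^{-\tau}a,e^{-\tau}c)]\le\E[M(\lambda,e^{-\tau}c)].
\]
As $\tau\to\infty$, the vector $e^{-\tau}c$ converges in distribution to $Z$. The function $M(\lambda,\cdot)$ is bounded and continuous, so the lemma follows.
\end{proof}

Fix an integer $B\ge4$, and put $\epsilon=1/B$ and $N=B^2$. Write $Z\wedge B$ for $Z$ with each coordinate truncated at $B$.

\begin{lemma}\label{lem:trunc}
$\E[M(\lambda,Z)]\le(1+\epsilon)\E[M(\lambda,Z\wed B)]$.
\end{lemma}
\begin{proof}
Let $(q,\pi)$ be an optimal dual solution for the capacities $Z\wedge B$, chosen as a function of $Z\wedge B$. By weak duality, $M(\lambda,Z)\le M(\lambda,Z\wedge B)+\sum_u\pi_u(Z_u-B)^+$. By memorylessness,
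\[
\E[\pi_u(Z_u-B)^+]=\E[\pi_u\one\{Z_u\ge B\}]\le\epsilon\E[\pi_u\min(Z_u,B)].
\]
Finally, $\sum_u\pi_u\min(Z_u,B)\le M(\lambda,Z\wedge B)$.
\end{proof}

\subsection{Our Algorithm}\label{sec:iidalg}

Let $z(c)$ be an optimal solution for $M(\lambda,c)$, chosen by a fixed rule. Call an offline vertex \emph{fresh} until something is assigned to it. Each $u$ has a counter $H_u$, initially zero. Divide $[0,1]$ into $N$ phases of equal length, and do the following in each phase.

\begin{enumerate}
\item Draw independent uniform variables $U_u\in[0,1)$. For $s=1,\dots,N$, let
\[
Z^s_u=\begin{cases}H_u-\ln\operatorname{frac}(U_u+s/N)&\text{if $u$ is fresh,}\\ H_u&\text{otherwise,}\end{cases}
\]
where $\operatorname{frac}$ denotes the fractional part.
\item Set $r=\frac1N\sum_{s}z(Z^s\wedge B)$ and $r_u=\sum_i r_{ui}$.
\item During the phase, assign each arrival of type $i$ to $u$ with probability $r_{ui}/\lambda_i$, whether or not $u$ is fresh. While $u$ is fresh, increase $H_u$ at rate $r_u$.
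\end{enumerate}
The last step is well defined because $\sum_u r_{ui}\le\lambda_i$.

\subsection{Proof of Theorem~\ref{thm:iid}}\label{sec:iidproof}

\begin{lemma}\label{lem:state}
In every phase, each $Z^s$ has the same distribution as $Z$. Moreover, at every time $t$,
\[
H_u\le h(t):=(1+\epsilon)(e^t-1).
\]
\end{lemma}
\begin{proof}
Given the state at the start of a phase, $Z^s$ is obtained from $H$ by adding independent exponentials $\xi_u$ to the fresh coordinates. It has the law of $Z$ in the first phase, and we check that a phase preserves its law.

Condition on the state and on $r$. Different offline vertices receive assignments by independent Poisson processes of rates $r_u$. So we may generate the phase from new exponentials $\xi_u$: a fresh vertex $u$ has its counter increased by $\min(\xi_u,r_u/N)$, and stays fresh exactly when $\xi_u>r_u/N$. By memorylessness, adding another exponential in the latter case gives a total increment distributed as $\xi_u$. This proves the first claim.

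The function $v\mapsto\min(-\ln v,B)$ on $(0,1)$ is non-increasing, takes values in $[0,B]$, and has integral at most $1$. The points $\operatorname{frac}(U_u+s/N)$ lie one in each of $N$ equal subintervals. So the average of the function over them is at most $1+B/N=1+\epsilon$. Hence $r_u\le H_u+1+\epsilon$ for a fresh $u$. It follows that $H_u'\le H_u+1+\epsilon$ at all times, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:level}
Fix $u\in L$ and $w>0$, and let $\mu=\E\big[\sum_{i:\,w_{ui}\ge w}z_{ui}(Z\wedge B)\big]$. Then $u$ receives an edge of weight at least $w$ with probability at least $(1-\epsilon)^2\,\Gamma\mu$.
\end{lemma}
\begin{proof}
Let $\tau$ be the first time $u$ receives such an edge, and let $F(t)=\Pr[\tau\le t]$. Fix a time $t$ inside the phase that starts at $t_0$, and let $\bar r=\sum_{i:\,w_{ui}\ge w}r_{ui}$ in this phase. By Lemma~\ref{lem:state}, $\E[\bar r]=\mu$. Therefore
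\[
F'(t)=\E[\bar r\,\one\{\tau>t\}]=\mu-\E[\bar r\,\one\{\tau\le t_0\}]-\E[\bar r\,\one\{t_0<\tau\le t\}].
\]
Suppose $\tau\le t_0$. Then $u$ stopped being fresh no later than $\tau$, possibly through a lighter edge, and its counter has not moved since. So $\bar r\le r_u\le H_u\le h(\tau)$. Next, given the state at $t_0$ and $r$, the event $t_0<\tau\le t$ has probability at most $\bar r/N\le\epsilon$. Together these give
\begin{equation}\label{eq:volterra}
F'(t)+\int_0^t h(s)F'(s)\,ds\ge(1-\epsilon)\mu.
\end{equation}

Define $\Omega(s)=\int_s^1\exp(-\int_s^t h)\,dt$ and $\omega=-\Omega'=1-h\Omega$. We have $\omega\ge0$, because $h(s)\Omega(s)\le2(e-1)s(1-s)<1$. Multiply \eqref{eq:volterra} by $\omega(t)$, integrate over $[0,1]$, and exchange the order of integration:
\[
F(1)=\int_0^1F'(s)\big(\omega(s)+h(s)\Omega(s)\big)\,ds\ge(1-\epsilon)\mu\,\Omega(0).
\]
Since $e^t-1-t\le1$ on $[0,1]$,
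\[
\Omega(0)=\int_0^1e^{-(1+\epsilon)(e^t-1-t)}\,dt\ge e^{-\epsilon}\int_0^1e^{1+t-e^t}\,dt=e^{-\epsilon}\,\Gamma\ge(1-\epsilon)\Gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Integrate Lemma~\ref{lem:level} over $w$ and sum over $u$. With Lemmas~\ref{lem:dual} and~\ref{lem:trunc}, the expected value in the Poisson model is at least
\[
(1-\epsilon)^2\,\Gamma\E[M(\lambda,Z\wedge B)]\ge(\Gamma-3\epsilon)\,\opt_{\mathrm P}.
\]
Take $B=\max(4,\lceil3/\varepsilon\rceil)$. The algorithm solves $N^2=B^4$ transportation problems.

We pass to exactly $n$ arrivals by simulation; see~\cite{HS,DFM} for earlier transfers of this kind. Draw a Poisson variable $K$ of mean $n$, and $K$ sorted uniform times. If $K\le n$, feed the first $K$ real vertices to the algorithm at these times. If $K>n$, place the real vertices at a uniformly random set of $n$ of the $K$ positions, and fill the other positions with independent samples. Carry out the assignments of the real vertices.

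Let $d=\E[(K-n)^+]/n=\E[(n-K)^+]/n$, so that $2d=\E|K-n|/n\le n^{-1/2}$. The sequence $\opt_k$ is non-decreasing, and $\opt_k/k$ is non-increasing by random subsampling. Hence $\opt_{\mathrm P}\ge(1-d)\opt_n$. Given the simulated run, the heaviest assignment of each offline vertex is real with probability $\min(1,n/K)$. So the samples cost at most
\[
\sum_{k>n}\Pr[K=k]\,(1-n/k)\,\opt_k\le d\cdot\opt_n.
\]
The competitive ratio is therefore at least $\Gamma-3\epsilon-2d$.
\end{proof}

\section{Non I.I.D.\ Arrivals}\label{sec:noniid}

\begin{theorem}\label{thm:noniid}
For non i.i.d.\ arrivals, there is an integral algorithm that matches every $u\in L$ with probability at least $0.7\cdot\Pr[u\text{ is matched in }\opt]$. In particular, it is $0.7$-competitive for vertex-weighted online stochastic matching.
\end{theorem}

\begin{theorem}\label{thm:hard}
For non i.i.d.\ arrivals, no fractional algorithm has a competitive ratio above $323/432<0.7477$, and no integral algorithm has a ratio above $0.747$. This holds for unweighted graphs with a known arrival order.
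\end{theorem}

Section~\ref{sec:shares} introduces the offline statistics, and Section~\ref{sec:pairs} gives the algorithm and outlines its analysis. We prove Theorem~\ref{thm:hard} in Section~\ref{sec:hard} and Theorem~\ref{thm:noniid} in Section~\ref{sec:full}.

\subsection{Shares and Ages}\label{sec:shares}

The \emph{share} of $u$ in $v_j$ is the independent estimator of~\cite{TWW},
\[
x_{u,j}(t)=\Pr[(u,v_j)\in\opt\mid t_j=t].
\]
The shares in one arrival sum to at most one. The \emph{age} of $u$ after step $j$ is the deterministic quantity
\[
y_{u,j}=\sum_{k\le j}\E[x_{u,k}(t_k)].
\]
The final age $y_{u,n}\le1$ is the probability that $\opt$ matches $u$.

For fixed $u$ and $j$, list the types of $v_j$ by non-increasing share, and lay them along $[0,1]$ as intervals whose lengths are their probabilities. Let $\hat x_{u,j}(s)$ be the share of the type at position $s$. The next lemma limits how often large shares can occur.

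\begin{lemma}\label{lem:budget}
For every $u\in L$ and $\theta\in(0,1)$,
\[
\sum_{j=1}^n\int_0^1\Big(\hat x_{u,j}(s)-\frac{\theta}{1-s}\Big)^+ds\le1-\theta+\theta\ln\theta.
\]
\end{lemma}
\begin{proof}
The $j$-th integrand is positive on an initial interval of some length $s_j<1$. Generate $t_j$ from a uniform position $\sigma_j\in[0,1]$, independently for each $j$. The probability that $\opt$ matches $u$ to some $v_j$ with $\sigma_j<s_j$ is $\sum_j\int_0^{s_j}\hat x_{u,j}$. It is at most the probability $1-P$ that such a $j$ exists, where $P=\prod_j(1-s_j)$. So the left-hand side is at most $1-P+\theta\ln P$, which is maximized at $P=\theta$.
\end{proof}

\subsection{Our Algorithm}\label{sec:pairs}

Add two dummy offline vertices that are never available. In each arrival, divide the missing share equally between them, so that the shares sum to one. Define
\[
\beta(y)=\tfrac57\big(1-\tfrac54e^{-y}\big)^+.
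\]
When $v_j$ arrives, write $x_u=x_{u,j}(t_j)$ and $Q_u=e^{-y_{u,j-1}}$. The algorithm offers $v_j$ to a random pair of offline vertices, in one of two ways.
\begin{itemize}
\item A \emph{fair pair} $\{u,u'\}$. If both are available, match $u$ with probability $Q_{u'}^2/(Q_u^2+Q_{u'}^2)$, and match $u'$ otherwise. If only one is available, match it.
\item An \emph{ordered pair} $(u,u')$. Match $u$ if it is available. Otherwise match $u'$ if it is available.
\end{itemize}
The pair is drawn as follows, independently of the current matching.
\begin{enumerate}
\item Suppose all shares are at most $1/2$. Lay them as half-open arcs on a circle of length one, and take two antipodal points uniformly at random. They select two distinct vertices, which form a fair pair. Each $u$ is in the pair with probability $2x_u$.
\item Suppose some $u$ has $x_u>1/2$. Draw $u'\ne u$ with probability $x_{u'}/(1-x_u)$; if $x_u=1$, let $u'$ be a dummy. Set
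\[
b=\min\{\beta(y_{u,j-1}),\,1-x_u\},\qquad \alpha=\frac{2x_u-1}{1-2b}\in(0,1].
\]
Use the ordered pair $(u,u')$ with probability $\alpha$, and the fair pair $\{u,u'\}$ otherwise.
\end{enumerate}

For the analysis, give each member of a fair pair a \emph{credit} of $1/2$. In an ordered pair, give credit $1-b$ to the first vertex and $b$ to the second. All other vertices get credit zero. Since $\alpha b+(1-\alpha)/2=1-x_u$ in the second case, we have in both cases:
\begin{equation}\label{eq:credit}
\text{given $t_j$, the expected credit of each vertex equals its share.}
\end{equation}

\paragraph{Proof Sketch.}
We compare the probability that $u$ is still available at age $y$ with a reference curve $A(y)$. Shares up to $1/2$ never push this probability above the curve. Larger shares may, but Lemma~\ref{lem:budget} bounds their total effect by a factor $e^{0.083}$. Since $A(1)e^{0.083}<0.3$, the ratio $0.7$ follows.

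\subsection{Hardness Result for Non I.I.D.\ Arrivals}\label{sec:hard}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $2k$ offline vertices, divided into $k$ groups of two. The following online vertices arrive in order, with all random choices uniform and independent:
\begin{enumerate}
\item $k-2$ vertices adjacent to all offline vertices;
\item one vertex adjacent to all members of two distinct random groups;
\item one vertex adjacent to both members of one random group;
\item for each group, one vertex adjacent to one random member of that group.
\end{enumerate}
There is always a perfect matching. The last $k$ vertices take one member of each group. The first $k$ vertices, taken in reverse order, can then greedily take the remaining members. So $\opt=2k$.

The \emph{load} of a group is its total matched fraction, which is at most $2$. Let $W$ be the total load after the first $k$ arrivals. A group whose members are then matched by fractions $a$ and $a'$ ends with expected load at most $1+(a+a')/2$. Hence
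\[
\E[\alg]\le k+\E[W]/2.
\]

\emph{Fractional algorithms.} Take $k=6$. Let $T\le4$ be the total load after four arrivals. Let $Y$ be the part of it in the two groups seen by the fifth vertex, so that $\E[Y\mid T]=T/3$. Suppose the fifth vertex adds $z\le1$. These two groups then have $4-Y-z$ unused capacity in total. So the sixth vertex adds at most $(4+(4-Y-z))/6$ in expectation, and
\[
\E[W]\le\E\Big[\tfrac{17}{18}T+\tfrac56z+\tfrac43\Big]\le6-\tfrac1{18}.
\]
The ratio is at most $(9-\frac1{36})/12=323/432$.

\emph{Integral algorithms.} Take $k=5$. We claim that in expectation at least $3/50$ of the first five vertices are unmatched. Condition on the first three steps. The claim is clear if one of these three vertices is unmatched. If they fill a group, then the fifth vertex is unmatched with probability at least $1/5$. Otherwise they occupy three different groups. With probability $3/10$, the fourth vertex sees only such groups. It then either stays unmatched or fills a group, which costs at least $1/5$ in expectation. This proves the claim, and the ratio is at most $\big(5+\frac12(5-\frac3{50})\big)/10=0.747$.
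\end{proof}

\subsection{Proof of Theorem~\ref{thm:noniid}}\label{sec:full}

Let $S_j$ be the set of offline vertices available after step $j$. We use repeatedly that $t_j$ and the pair drawn at step $j$ are independent of $S_{j-1}$. If the partner of $u$ is a dummy, then $u\notin S_j$, and all upper bounds below hold trivially.

\subsubsection{Sets of Vertices}

The following invariant is from~\cite{CHS}. We check that ordered pairs preserve it.

\begin{lemma}\label{lem:sets}
For every $R\subseteq L$ and every $j$, we have $\Pr[R\subseteq S_j]\le\prod_{u\in R}e^{-y_{u,j}}$.
\end{lemma}
\begin{proof}
We use induction on $j$. Let $Q(R)=\prod_{u\in R}Q_u$, and condition on $t_j$ and the pair. We claim that $\Pr[R\subseteq S_j]$ is at most $Q(R)$ times one minus the total credit in $R$.

If the pair misses $R$, this is the induction hypothesis. If $R$ contains both members of the pair, or the first member of an ordered pair, then the probability is zero. Otherwise $R$ contains exactly one member $u$, and $R\subseteq S_j$ requires that $R\cup\{u'\}\subseteq S_{j-1}$ and that the partner $u'$ is chosen. For a fair pair, this has probability at most
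\begin{equation}\label{eq:fair}
Q(R)\,Q_{u'}\,\frac{Q_u^2}{Q_u^2+Q_{u'}^2}\le Q(R)\,\frac{Q_u}2\le\frac{Q(R)}2.
\end{equation}
For the ordered pair $(u',u)$, it has probability at most $Q(R)Q_{u'}\le Q(R)(1-b)$, since $\beta(y)\le1-e^{-y}$. This proves the claim. By \eqref{eq:credit},
\[
\Pr[R\subseteq S_j]\le Q(R)\Big(1-\sum_{u\in R}(y_{u,j}-y_{u,j-1})\Big)\le\prod_{u\in R}e^{-y_{u,j}}.\qedhere
\]
\end{proof}

\subsubsection{A Single Vertex}

Define the reference rate and the reference curve by
\[
\rho(y)=\min\Big\{2-\frac1{1+y},\ \frac75\Big\},\qquad A(y)=\exp\Big(-\int_0^y\rho\Big).
\]
Thus $A(y)=(1+y)e^{-2y}$ for $y\le2/3$, and $A(y)=\frac53e^{-9/5}e^{\frac75(1-y)}$ for $y\ge2/3$. Since $A(y)\ge(1+y)e^{-2y}$ and $2-\rho(y)\ge1/(1+y)$ for all $y\ge0$,
\begin{equation}\label{eq:ref}
A(y)\,(2-\rho(y))\ge e^{-2y}.
\end{equation}

For the next two lemmas, fix $u$ and $j$, and abbreviate
\[
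y=y_{u,j-1},\qquad\rho=\rho(y),\qquad\eta=\rho-1\in[0,\tfrac25],\qquad c=\min\{\eta,\tfrac15\}.
\]
Define
\[
g(x)=\min\{1,\ \rho x-c\,(2x-1)^+\}.
\]
The function $g$ is non-decreasing on $[0,1]$, and it satisfies $g(x)\ge x$. For $x\ge1/2$, it also satisfies
\begin{equation}\label{eq:glow}
g(x)\ge(1-\eta)x+\eta.
\end{equation}

\begin{lemma}\label{lem:single}
Suppose $U\ge\max\{\Pr[u\in S_{j-1}],\,A(y),\,\frac45e^{-y}\}$. Then
\[
\Pr[u\in S_j]\le U\cdot\big(1-\E[g(x_{u,j}(t_j))]\big).
\]
\end{lemma}
\begin{proof}
Condition on $t_j$ and the pair, and bound $\Pr[u\in S_j]$ according to the role of $u$.
\begin{itemize}
\item If $u$ is not in the pair, the probability is at most $U$.
\item If $u$ is in a fair pair, it is at most $Q_u^2/2\le U(1-\rho/2)$, by \eqref{eq:fair} with $R=\{u\}$ and by \eqref{eq:ref}.
\item If $u$ is first in an ordered pair, it is zero.
\item If $u$ is second in the ordered pair $(u',u)$, it is at most $\Pr[\{u,u'\}\subseteq S_{j-1}]$. By Lemma~\ref{lem:sets} and $Q_u\le\frac54U$, this is at most
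\[
\min\{U,Q_uQ_{u'}\}\le U\min\{1,\tfrac54Q_{u'}\}=U\big(1-\tfrac75\beta(y_{u',j-1})\big)\le U(1-\rho b).
\]
\end{itemize}
Now condition only on $t_j$, and let $x$ be the share of $u$. If $x\le1/2$, then $u$ is never first in an ordered pair. So \eqref{eq:credit} gives the bound $U(1-\rho x)=U(1-g(x))$.

If $x>1/2$, the bound is $U(1-\tilde g)$ with $\tilde g=\alpha+(1-\alpha)\rho/2$, and we must show that $\tilde g\ge g(x)$. This is clear if $\alpha=1$. Otherwise $b=\beta(y)$, and
\[
\rho x-\tilde g=\frac{2x-1}2\Big(1+\eta-\frac{1-\eta}{1-2\beta(y)}\Big).
\]
This is at most $(2x-1)\eta$, because $0\le\beta(y)<1/2$. It is at most $(2x-1)/5$ provided that $\beta(y)\ge(\eta-\frac15)/(\eta+\frac35)$. As $\eta\le y/(1+y)$, it suffices to check that
\[
\frac57\Big(1-\frac54e^{-y}\Big)\ge\frac{4y-1}{8y+3},\qquad\text{that is,}\qquad 4e^y(12y+22)\ge25(8y+3).
\]
By $e^y\ge1+y+y^2/2$, the two sides of the last inequality differ by at least $92y^2-64y+13$. This quadratic has negative discriminant, so it is positive.
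\end{proof}

\subsubsection{The Cost of One Step}

We now compare the factor in Lemma~\ref{lem:single} with the decay of $A$. Define
\[
\kappa_j=\int_0^1\bigg[\frac25\Big(\hat x_{u,j}(s)-\frac{1/2}{1-s}\Big)^++\Big(\hat x_{u,j}(s)-\frac{4/5}{1-s}\Big)^+\bigg]ds.
\]

\begin{lemma}\label{lem:step}
$A(y_{u,j-1})\cdot\big(1-\E[g(x_{u,j}(t_j))]\big)\le A(y_{u,j})\,e^{\kappa_j}$.
\end{lemma}
\begin{proof}
Let $m(s)=\int_0^s\hat x_{u,j}$ and $G(s)=\int_0^sg(\hat x_{u,j})$. Then $m(s)\le G(s)\le s$. Also $y+m(1)=y_{u,j}$ and $G(1)=\E[g(x_{u,j}(t_j))]$.

Fix $s<1$ and write $x=\hat x_{u,j}(s)$, $g=g(x)$, $m=m(s)$, and $G=G(s)$. Except at finitely many $s$, the derivative of $\ln\big((1-G(s))/A(y+m(s))\big)$ is
\[
\Delta=\rho(y+m)\,x-\frac g{1-G}.
\]
We show that $\Delta$ is at most the integrand of $\kappa_j$. Integrating and letting $s\to1$ then proves the lemma.

\emph{Case 1: $g=1$.} All earlier positions have shares at least $x$, so $G=s$. Then
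\[
\Delta\le\frac75x-\frac1{1-s}=\frac25\Big(x-\frac{1/2}{1-s}\Big)+\Big(x-\frac{4/5}{1-s}\Big).
\]

In the other cases we use $\rho(y+m)-\rho\le(1-\eta)^2m$. For $y<2/3$, this holds because $\rho(\cdot)$ is concave with derivative $(1+y)^{-2}=(1-\eta)^2$ at $y$. For $y\ge2/3$, the left side is zero. When $g<1$, we get
\[
\Delta\le c\,(2x-1)^+-D,\qquad\text{where }D=\frac{gG}{1-G}-(1-\eta)^2xm.
\]

\emph{Case 2: $x\le1/2$.} Since $g\ge x$ and $G\ge m$, we have $D\ge0$ and $\Delta\le0$.

\emph{Case 3: $x>1/2$ and $g<1$.} Put $\delta=2x-1$ and $\gamma=(1-\eta)x+\eta$. Earlier shares are at least $x$, so $m\ge xs$. By \eqref{eq:glow}, we have $g\ge\gamma$ and
\[
G\ge(1-\eta)m+\eta s=\gamma s+(1-\eta)(m-xs).
\]
Using $gG/(1-G)\ge\gamma G+\gamma G^2$ and $\gamma\ge(1-\eta)x$, we obtain
\begin{align*}
D&\ge\big(\gamma^2-(1-\eta)^2x^2\big)s+(1-\eta)\big(\gamma-(1-\eta)x\big)(m-xs)+\gamma^3s^2\\
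&\ge\eta\big(1+(1-\eta)\delta\big)s+\gamma^3s^2.
\end{align*}
Moreover, $\gamma^3\ge(1+\eta)^3/8\ge2\eta^2$. The last inequality holds because $(1+\eta)^3/\eta^2$ decreases on $(0,\frac25]$ and equals $17.15$ at $\frac25$.

Let $q=\min\{\delta,s/(1-s)\}$. Then $q\le s(1+q)\le2s$, and therefore
\[
D\ge\eta\big(1+(1-\eta)q\big)s+\eta^2qs=\eta s(1+q)\ge\eta q\ge cq.
\]
Hence
\[
\Delta\le c(\delta-q)=c\Big(2x-\frac1{1-s}\Big)^+\le\frac25\Big(x-\frac{1/2}{1-s}\Big)^+.\qedhere
\]
\end{proof}

\subsubsection{Summary}

\begin{proof}[Proof of Theorem~\ref{thm:noniid}]
Fix $u\in L$ and let
\[
U_j=\max\big\{A(y_{u,j})\,e^{\kappa_1+\dots+\kappa_j},\ \tfrac45e^{-y_{u,j}}\big\}.
\]
We show by induction that $\Pr[u\in S_j]\le U_j$. We have $U_0=1$. Lemma~\ref{lem:single} applies with $U=U_{j-1}$, and multiplies this bound by $1-\E[g(x_{u,j}(t_j))]$. By Lemma~\ref{lem:step}, this factor takes the first term of $U_{j-1}$ to at most the first term of $U_j$. It does the same for the second term, because $g(x)\ge x$. This completes the induction.

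Let $\mu=y_{u,n}$ be the probability that $\opt$ matches $u$. If $\mu\le3/4$, then by Lemma~\ref{lem:sets} the algorithm matches $u$ with probability at least
\[
1-e^{-\mu}\ge\tfrac43(1-e^{-3/4})\,\mu\ge0.7\mu.
\]

Suppose now that $r:=1-\mu\le1/4$. Lemma~\ref{lem:budget} with $\theta=1/2$ and $\theta=4/5$ gives
\[
\sum_j\kappa_j\le\frac{1-\ln2}5+\frac15+\frac45\ln\frac45<0.083.
\]
We have $\frac53e^{-9/5+0.083}<0.2994$ and $\frac4{5e}<0.2944$. So both terms of $U_n$ are at most $0.3\,e^{7r/5}$. Finally, $0.3\,e^{7r/5}\le0.3+0.7r$ on $[0,\frac14]$. Indeed, the left side is convex, the two sides agree at $r=0$, and at $r=\frac14$ they are less than $0.426$ and equal to $0.475$, respectively. Therefore
\[
\Pr[u\in S_n]\le0.3+0.7r=1-0.7\mu.
\]
Multiplying the matching probabilities by $w_u$ and summing over $u$ gives $\E[\alg]\ge0.7\cdot\E[\opt]$.
\end{proof}

\end{document}
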